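\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{The randomized complexity of cake cutting with unequal shares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A proportional division of a cake gives each of $n$ players a piece, not necessarily connected, that is worth at least her demand to her. Cseh and Fleiner showed that for integer demands with sum $D$, the deterministic query complexity of finding such a division is $\Theta(n\log D)$.

We prove that the randomized complexity is $\Theta(n+\log D)$. First we give a protocol that always returns an exactly proportional division and asks $O(n+\log D)$ Robertson--Webb queries in expectation. This is new already for equal shares, where it lowers the $O(n\log n)$ bound of Even and Paz to $O(n)$. Then we prove a matching lower bound, valid even for protocols that may err. Finally, we show that arbitrary real demands can be met up to a factor $1-\varepsilon$ with $O(n+\log(1/\varepsilon))$ expected queries.
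\end{abstract}

\section{Introduction}

A cake is a divisible resource whose parts are valued differently by $n$ players. Each player is entitled to a given share of it. A division is proportional if every player receives at least that share according to her own measure~\cite{Ste48}.

A protocol learns about the measures through the two queries of the Robertson--Webb model~\cite{RW98,WS07}. It may ask a player to \emph{cut} off a piece of prescribed value, or to \emph{evaluate} a given piece. Its complexity is the total number of queries.

For deterministic protocols this complexity is known. It is $\Theta(n\log n)$ for equal shares, and $\Theta(n\log D)$ for integer demands with sum $D$. In both cases the known protocols pay a logarithmic number of queries for every player. In this paper we show that a randomized protocol has to pay the logarithm only once, without giving up exact proportionality.

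\subsection{Related work}

\textbf{Equal shares} Even and Paz~\cite{EP84} gave a deterministic protocol with $O(n\log n)$ queries. They also gave a randomized one with $O(n)$ expected cuts, which still uses $O(n\log n)$ evaluations. Recently Arndt, Im, Moseley and Pruhs~\cite{AIMP26} achieved $O(n)$ cuts deterministically, using $O(n^2)$ evaluations. The closest predecessor of our upper bound is the randomized protocol of Edmonds and Pruhs~\cite{EP06}. It asks $O(n)$ queries in total, but guarantees each player only a constant fraction of her share.

\textbf{Unequal shares} Robertson and Webb~\cite{RW98} treat two players with the Cut Near-Halves protocol and add further players one at a time. Cseh and Fleiner~\cite{CF20} obtained the bound $O(n\log D)$, which to our knowledge has not been improved.

\textbf{Irrational demands} Finite protocols appear in~\cite{Bar95,SZ99,CF20,JJ21}. Brandl and Mackenzie~\cite{BM25} proved that no deterministic protocol has a bounded number of queries if some share is irrational.

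\textbf{Lower bounds} For deterministic protocols, Woeginger and Sgall~\cite{WS07} proved the bound $\Omega(n\log n)$ for connected pieces. Edmonds and Pruhs~\cite{EP11} removed the connectivity assumption, and Cseh and Fleiner~\cite{CF20} proved the bound $\Omega(n\log D)$ for unequal shares. For randomized protocols, $\Omega(n\log n)$ is known under either of two restrictions: the players answer with limited precision~\cite{EP11}, or the pieces must be connected, as shown by Arndt, Pruhs and Tran~\cite{APT26}. Our protocol uses exact answers and disconnected pieces, so it shows that these restrictions cannot simply be dropped.

\subsection{Our contribution}

Section~\ref{sec:prel} fixes the model and Section~\ref{sec:known} recalls the known protocols. After three subroutines in Section~\ref{sec:tools}, we present our protocol in Section~\ref{sec:protocol} and complete its analysis in Section~\ref{sec:analysis}. It finds an exactly proportional division with $O(n+\log D)$ expected queries (Theorem~\ref{th:upper}). The hidden constant is very large, and we do not try to optimize it.

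The protocol admits the players in rounds, each time adding a small constant fraction of newcomers. Their pieces are placed by sampling, which leaves some players slightly short. Such deficits arise only if the players disagree, and disagreement allows mutually profitable trades. We show that $O(n)$ samples and at most one binary search find trades that pay for all deficits of a round.

Several ingredients come from earlier work. Inserting players into an existing division goes back to Fink~\cite{Fin64}. Players claim random intervals of prescribed value in~\cite{EP06}. Turning a disagreement into slack is the idea behind the protocols for irrational demands~\cite{Bar95,SZ99,CF20}. Our binary search is a randomized relative of Cut Near-Halves.

Section~\ref{sec:lower} proves the lower bound $\Omega(n+\log D)$ for every demand vector that contains a unit demand. Hence the worst-case randomized complexity is $\Theta(n+\log D)$ for all $2\le n\le D$. Section~\ref{sec:irrat} deals with real demands.

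\section{Preliminaries}\label{sec:prel}

The cake is $[0,1)$, and a \emph{piece} is a finite union of half-open intervals. There are $n\ge2$ players. Player $p$ has an absolutely continuous measure $\mu_p$ and a demand $d_p\in\mathbb Z^+$. Her \emph{share} is $d_p/D$, where $D=\sum_p d_p$. All players give the cake the same total value, which we rescale when convenient.

\begin{definition}
A \emph{division} is a partition of the cake into pieces, one for each player. It is \emph{proportional} if every player values her piece at least at her share of the whole cake.
\end{definition}

We use the queries of Woeginger and Sgall~\cite{WS07}.
\begin{itemize}
\item The \emph{cut query} $(p,\alpha)$ returns the leftmost $x$ with $\mu_p([0,x))=\alpha$.
\item The \emph{eval query} $(p,x)$ returns $\mu_p([0,x))$.
\end{itemize}
Our protocol evaluates only at points returned by earlier cuts, while our lower bound allows any $x$. A randomized protocol may draw uniform random reals, and computation is free. Expectations refer to the protocol's random choices on a fixed input. We write $a^+=\max(a,0)$ and $a^-=\max(-a,0)$.

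\textbf{Arcs} Let $X$ be a piece with $\mu_t(X)>0$. Glue its intervals into a circle, and parametrize the circle by the leftmost quantiles of $\mu_t$. An \emph{arc of value $y\le\mu_t(X)$} of player $t$ runs from quantile $u$ to quantile $u+y$, modulo $\mu_t(X)$. It is \emph{random} if $u$ is uniform. Every point of $X$ lies in a random arc with probability $y/\mu_t(X)$, even if it belongs to a region worthless to $t$.

Once the players concerned have evaluated the intervals of $X$, an arc is cut and evaluated with $O(1)$ queries. It creates at most two cut points.

\textbf{Slivers} Let $\nu$ be a multiple of some player's measure, restricted to a piece, and let $0<\eta<1$. Player $t$ obtains an \emph{$\eta$-sliver of value $y$} by drawing random arcs $A$ of value $y$ in $X$ until
\begin{equation}\label{eq:sliver}
\nu(A)\le \frac{y\,\nu(X)}{(1-\eta)\,\mu_t(X)} .
\end{equation}
By Markov's inequality each draw succeeds with probability at least $\eta$. So the expected number of draws is at most $1/\eta$, and the sliver contains any given point with probability at most $y/(\eta\mu_t(X))$.

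\textbf{Counted values} We maintain lower bounds on the players' values. Each part of a player's piece is \emph{counted} by a fixed multiple of her measure, with factor at most $1$. When a player takes an arc, she takes it from its present holders, who lose its counted value. For a sliver, $\nu$ is always the counted measure of the player it is meant to be taken from.

\begin{lemma}\label{le:pz}
Let $V_1,\dots,V_h$ be independent with values in $[0,b]$. Let $0\le U\le\sum_iV_i$ and $\E U\ge a\sum_i\E V_i>0$, where $0<a\le1$. Then
\[
\Pr\bigl(U\ge \tfrac12\E U\bigr)\ge\frac{a^2}{4}\cdot\frac{\E U}{\E U+b}.
\]
\end{lemma}
\begin{proof}
We have $\E U^2\le(\sum_i\E V_i)^2+b\sum_i\E V_i\le\E U(\E U+b)/a^2$. Apply the Paley--Zygmund inequality $\Pr(U\ge\E U/2)\ge(\E U)^2/(4\E U^2)$.
\end{proof}

\section{Known protocols}\label{sec:known}

The protocols of Even and Paz and of Cseh and Fleiner repeatedly split the cake into two near-halves, and route each player to a side that she values enough.

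\begin{theorem}[\cite{EP84,CF20}]\label{th:known}
For equal shares, a proportional division into $n$ intervals can be found deterministically with $O(n\log n)$ queries. For integer demands with sum $D$, a proportional division can be found deterministically with $O(n\log D)$ queries.
\end{theorem}

We use only the first statement, for a constant number of players. The next example shows why the halving steps cannot just be replaced by random choices.

\begin{example}
Two players have demands $1$ and $D-1$. The second has the Lebesgue measure. The first has density $1-\delta$, with her remaining mass on a tiny hidden interval. A random arc worth $1/D$ to the first player has expected length $1/D$. For small $\delta$, however, it is slightly too long with probability about $1-1/D$.
\end{example}

An arc containing the hidden interval saves about $D$ times the typical loss. One search for such an arc can therefore pay for the losses of many players.

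\section{Three subroutines}\label{sec:tools}

\subsection{Absorbing deficits}

If the total surplus exceeds the total deficit and is spread evenly, then random arcs repair the division.

\begin{lemma}\label{le:absorb}
Let the cake have value $1$, and let $h$ players have shares $w_p$ with sum $1$. Suppose that a division into $N$ intervals gives player $p$ the value $u_p$, and that
\[
\sum_p\min(u_p-w_p,\ \sigma w_p)\ge c\sigma,\qquad\text{where }0<c\le1\text{ and }0<\sigma\le c/100 .
\]
Then $O(N+h/c^3)$ expected queries and $O(h/c^3)$ new cut points yield a proportional division with probability at least $1/2$.
\end{lemma}

\begin{proof}
Count the piece of $p$ at $\min(u_p,(1+\sigma)w_p)$, and call this number $u_p$ from now on. Then $\sum_p(u_p-w_p)\ge c\sigma$. Put $m=\lceil10^4h/c^3\rceil$ and $\delta=\sigma/m$.

We perform at most $m$ steps, and stop when every counted value has reached the corresponding share. In a step, a player below her share draws random arcs of value $\delta$ in the whole cake, until she finds one whose present counted value is at most $100\delta/c$. She takes it and counts it at $\delta$. A draw costs $O(1)$ queries, because only the intervals at its two ends need to be evaluated again. The total counted value never exceeds $1+2\sigma\le2$, so a draw is accepted with probability at least $1-c/50$. Thus the accepted arc contains any given point with probability at most $(1+c/25)\delta$.

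Let $L_p$ be the value that $p$ loses from her initial piece, and $L'_p$ the value she loses from her arcs. Then $\E\sum_pL'_p\le2\sigma^2$. Subtracting from each increment of $L_p$ its conditional expectation gives a martingale, whose final value $\xi_p$ satisfies
\[
L_p\le(1+c/25)\sigma u_p+\xi_p,\qquad \E\xi_p^2\le(100\delta/c)\cdot2\sigma u_p .
\]
By the Cauchy--Schwarz inequality, $\E\sum_p|\xi_p|\le2\sigma\sqrt{100h/(cm)}\le c\sigma/5$.

Suppose that all $m$ steps are performed. Let $a_p$ be the total value of the arcs taken by $p$, so $\sum_pa_p=\sigma$. Before her last step she was below her share, and hence
\[
a_p\le\delta+L'_p+|\xi_p|+w_p-u_p+(1+c/25)(1+\sigma)\sigma w_p .
\]
The right side is nonnegative, so this also holds if she took no arc. Summing over $p$ gives $\sum_p(L'_p+|\xi_p|)\ge0.9c\sigma$. The left side has expectation at most $0.22c\sigma$, so this event has probability below $1/2$.
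\end{proof}

\subsection{Settling}

A \emph{menu} is a finitely supported random variable $Z$ with $\E Z\ge0$ that we can sample. Fix $\kappa=1/6400$. The \emph{level} of the menu is the least $m\ge0$ with $\Pr(Z\ge-m)\ge\kappa$. By minimality,
\begin{equation}\label{eq:level}
\Pr(Z>-\ell)\le\kappa\qquad\text{whenever }0<\ell\le m .
\end{equation}
Let $Z^*$ be the first positive value among $1/\kappa$ samples, or $0$ if there is none. If $m>0$, then $\Pr(Z>0)\le\kappa$. Since $(1-\kappa)^{1/\kappa}\ge1/4$, for every $b$ we then have
\begin{equation}\label{eq:star}
\E[Z^*;\,Z^*\le b]\ge\frac{1}{4\kappa}\,\E[Z;\,0<Z\le b].
\end{equation}

Suppose that $h$ menus $Z_i$ with levels $m_i$ have current \emph{losses} $\ell_i\ge0$. A \emph{settling step} chooses $i$ with probability proportional to $\ell_i$, samples $Z_i$, and replaces $\ell_i$ by $\min(\ell_i,Z_i^-)$. Some outcomes may be declared void and ignored, provided that their probability, given the past and $i$, is at most $\kappa/2$. \emph{Settling} performs a uniformly random number of steps from $\{0,\dots,8h/\kappa-1\}$, and stops early if all losses are zero.

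\begin{lemma}\label{le:settle}
With probability at least $1/2$, after settling the menus with $\ell_i\le m_i$ carry at least half of the total loss. In this case $\sum_i\ell_i\le2\sum_im_i$.
\end{lemma}
\begin{proof}
In a state that violates the claim, the next step brings a new menu to $\ell_i\le m_i$ with probability at least $\frac12\cdot\frac\kappa2$. This can happen at most $h$ times. So the expected number of such states is at most $4h/\kappa$, which is half the number of possible stopping times.
\end{proof}

\subsection{Many two-player cuts at once}

\begin{lemma}\label{le:cuts}
For $1\le i\le h$, let $X_i$ be a piece with a \emph{taker}, who values it positively, and an \emph{owner}, whose measure on $X_i$ is scaled to a measure $\rho$ with $\rho(X_i)=1$. Suppose that both have evaluated its intervals. Let $x_i\in(0,1)$ be a multiple of $1/Q$. Then $O(h+\log Q)$ queries give arcs $A_i$, each worth an $x_i$-fraction of $X_i$ to its taker, such that with probability at least $1/20$,
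\[
\sum_i\bigl(x_i-\rho(A_i)\bigr)^+\ge100\sum_i\bigl(x_i-\rho(A_i)\bigr)^- .
\]
\end{lemma}

\begin{proof}
For $0\le l<Q$, let $A_{il}$ be the arc between the fractions $lx_i$ and $(l+1)x_i$ of the taker's value, modulo $1$. These arcs wind around $X_i$ exactly $x_iQ$ times. So $Z_i=x_i-\rho(A_{il})$, with $l$ uniform, is a menu of mean zero. The sum of its entries over any range of consecutive $l$ costs $O(1)$ queries.

For each $i$ we keep the best arc seen so far. Sample every menu once and run settling. Let $\ell_i$ be the resulting losses and $T=\sum_i\ell_i$. We may assume that $T>0$ and that the event of Lemma~\ref{le:settle} holds.

Now sample every menu $1/\kappa$ more times. In addition, choose one menu with probability $\ell_i/T$ and search it as follows. The \emph{weight} of a range of indices is the positive part of the sum of $x_i-\rho(A_{il})+\ell_i$ over the range. Start from the full range, whose weight is $Q\ell_i$. Repeatedly halve the range, moving to a half with probability proportional to its weight. The weights of the halves sum to at least the weight of the range. By induction, each range is reached with probability at most its weight divided by $Q\ell_i$.

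Losses never grow, so it suffices to find positive entries, from distinct menus, with sum at least $b=100T$. Call a menu with $0<\ell_i\le m_i$ \emph{mild} if $\E[Z_i;0<Z_i\le b]\ge\ell_i/2$.

Suppose that the mild menus carry at least $T/4$ of the loss. By~\eqref{eq:star}, their variables $Z_i^*\mathbf 1_{Z_i^*\le b}$ have total expectation at least $T/(32\kappa)=2b$. By Lemma~\ref{le:pz}, they sum to at least $b$ with probability at least $1/6$.

Otherwise, with probability at least $1/4$, the searched menu has $0<\ell_i\le m_i$ and is not mild. By~\eqref{eq:level}, the search then ends at an entry of value at most $b$ with probability at most
\[
\frac{\E[(Z_i+\ell_i)^+;\,Z_i\le b]}{\ell_i}\le\Pr(Z_i>-\ell_i)+\frac{\E[Z_i;\,0<Z_i\le b]}{\ell_i}\le\kappa+\frac12 .
\]
In both cases we succeed with conditional probability at least $1/10$.
\end{proof}

\section{Our protocol}\label{sec:protocol}

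\subsection{Reduction to a single round}

\begin{proposition}\label{pr:round}
There is an integer $\Gamma\ge2$ with the following property. Suppose that $k$ \emph{old} players hold a division into $N$ intervals in which each has at least the share $1/k$. Let at most $k$ \emph{newcomers} have positive shares with sum $\gamma'\le1/\Gamma$. Let $Q$ be a common denominator of these shares and of $\gamma'/k$.

Then a division that gives each newcomer at least her share, and each old player at least the share $(1-\gamma')/k$, can be found with $O(k+N+\log Q)$ expected queries. It has $N+O(k)$ intervals.
\end{proposition}

\begin{theorem}\label{th:upper}
For any $n$ players with integer demands summing to $D$, our protocol terminates with probability one and returns a proportional division into $O(n)$ intervals. It asks $O(n+\log D)$ queries in expectation.
\end{theorem}

\begin{proof}
We first divide the cake among $k\ge2\Gamma$ players with equal shares. Solve the problem for $k_1=2\Gamma$ of them by Theorem~\ref{th:known}. Then pass from $k_i$ to $k_{i+1}=\min(k,k_i+\lfloor k_i/\Gamma\rfloor)$ players by Proposition~\ref{pr:round}, with $Q=k_ik_{i+1}$. Apart from the last step, the $k_i$ grow geometrically. So the $i$th division has $O(k_i)$ intervals, and the total expected cost is $O(k)$.

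For general demands put $k=\Gamma n$ and $u=(1-1/\Gamma)/k$. Since $\sum_p\lfloor d_p/(Du)\rfloor\ge1/u-n\ge k$, there are integers $r_p\ge0$ with sum $k$ and $r_pu\le d_p/D$. Replace player $p$ by $r_p$ clones, and divide the cake equally among all $k$ clones. Then run one more round, in which the positive remainders $d_p/D-r_pu$ are the shares of the newcomers. They sum to $1/\Gamma$, and we may take $Q=D\Gamma k$. Each player receives the pieces of her clones and of her remainder.
\end{proof}

It remains to prove Proposition~\ref{pr:round}. We describe an \emph{attempt} that has the stated expected cost and succeeds with probability at least a positive constant. Success is checked by letting the players evaluate their pieces. After a failure we start again from the old division.

\subsection{Columns, requests, probes and vouchers}

Put $\theta=10^{-11}$. We choose a sufficiently large integer $K$, and then a sufficiently large $\Gamma$. Write $\gamma=1/\Gamma$ and $\zeta=\sqrt\gamma$. We may assume that $\gamma K\le\zeta\le\theta$.

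\textbf{Columns} Rescale the value of the cake to $M=Kk$. A player's \emph{target} is $M$ times her new share. Each old player cuts her piece into $K$ parts of equal value, called \emph{columns}. She is their \emph{owner}, and she initially counts each of them at $1$. Let $\rho$ be the resulting counted measure on the cake, and let $I_1,\dots,I_M$ be the columns. The \emph{entry} of player $p$ for column $j$ is
\[
Y(p,j)=\mu_p(I_j)-1\ge-1,\qquad\text{so that}\quad\sum_jY(p,j)=0 .
\]
The columns consist of $N'\le N+M$ intervals. A column is \emph{ragged} if it has more than $N'/k$ of them. At most a $1/K$ fraction of the columns is ragged. During an attempt, columns that are in use will be \emph{marked}.

\textbf{Requests} Each old player can spare $\gamma'K$. We split the newcomers' targets into \emph{requests} and assign each request to an old player, its \emph{supplier}, so that the requests of every supplier total $\gamma'K$. To do so, give each newcomer with target below $\gamma'K$ a supplier of her own, and let the other newcomers fill the remaining capacities one after the other. Every supplier gets at most three requests. The size $x$ of a request is a multiple of $1/Q$ and is at most $\gamma K$.

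\textbf{Probes} A \emph{probe} of player $p$ starts at a point drawn according to $\mu_p$. She moves from this point around its column $I_j$, evaluating interval after interval, until she has passed the value $100$ or has seen the whole column.
\begin{itemize}
\item If $\mu_p(I_j)<100$, the probe is \emph{ordinary}. Its \emph{block} is $I_j$, and its \emph{saving} is $z=1-1/\mu_p(I_j)$.
\item Otherwise it is \emph{rich}. Its block is the arc of value $100$ that she passed, and its saving is $z=1$.
\end{itemize}
Column $j$ is probed with probability $\mu_p(I_j)/M$. Hence
\begin{equation}\label{eq:probe}
\E z\ge0\qquad\text{and}\qquad\E z^+\ge\frac1M\sum_jY^+(p,j).
\end{equation}
Each point lies in the block with probability at most $100/M$, so a probe costs $O(1+N'/M)$ queries in expectation. If $p$ goes on to take a random arc of value $y$ in the block, then each point of the cake lies in that arc with probability at most $y/M$.

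The menu of a request of size $x$ is $Z=xz$, where $z$ is the saving of a probe of the requesting player. A request may adopt one probe as its \emph{pick}. An ordinary probe can be adopted only if its column is unmarked, and the column is then marked.

\textbf{Vouchers} Our operations leave some players with a \emph{debt} and others with a \emph{surplus}. A surplus is always attached to a column. Suppose that a player has a surplus $g\le\theta$ at column $j$, and counts her part of $I_j$ at no more than $v\in[1,1+\theta]$. We use $v=1$ unless stated otherwise.

To \emph{cash} the surplus at a column $J$, the owner $t$ of $J$ takes from $I_j$ a $(\theta/20)$-sliver of value
\begin{equation}\label{eq:cash}
y=(1-\theta/20)\,g\,\min\bigl(1,\mu_t(I_j)/v\bigr)\ \ge\ g\bigl(1-2\theta-Y^-(t,j)\bigr).
\end{equation}
By~\eqref{eq:sliver}, this costs the first player at most $g$. We record a \emph{voucher} of size $y$ on $J$, and we mark $J$. Thus $t$ can afford to lose the value $y$ from $J$.

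\subsection{Openings}

An attempt begins by looking for a gain. Old players gain through two kinds of trade.

A \emph{cycle} uses three columns $J_1,J_2,J_3$ and three independent uniformly random \emph{voucher columns}. The owner of $J_{i-1}$ takes $J_i$, with indices modulo $3$. Let $Y_i$ be her entry for $J_i$. She has the debt $Y_i^-$ and the surplus $g_i=\min(Y_i^+,\theta)$, and she counts $J_i$ at $1-Y_i^-+g_i$. She cashes the surplus at the $i$th voucher column, with $v=1+g_i$. The \emph{score} of the cycle is the sum of its vouchers minus $1.001$ times the sum of its debts. The score is computed in advance, and the cycle is executed only if it is positive.

An \emph{exchange} uses a uniformly random column $J$, with owner $p$, and an independent uniformly random voucher column, with owner $t$. Player $p$ makes a probe. If the probe is ordinary, the exchange uses its column as well. The exchange is executed only if $p$ values the probed column at least at $1+\theta$ and $Y(t,J)\ge-\theta/4$. In this case $p$ receives the value $\zeta$ from the probed column, and cashes the surplus $\zeta$, attached to $J$, at the voucher column. For an ordinary probe she takes a $(\theta/20)$-sliver, and the owner's loss is a debt. For a rich probe she takes an arc in Step~7 below.

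A trade is \emph{dropped} if two of the columns it uses coincide, if one of them is marked, or if a voucher column is ragged. The columns used by an executed trade are marked. There are six \emph{openings}.

\begin{enumerate}
\item[(a)] Do nothing.
\item[(b)] Each request in turn probes until its saving is positive, at most $1/\kappa$ times. It adopts the positive probe if possible.
\item[(c)] Each request probes once, and one request is chosen with probability proportional to $Z^-$. Its player evaluates all columns. If possible, it adopts a probe of largest saving.
\item[(d)] Try $k$ cycles in turn, with independent uniformly random columns.
\item[(e)] Sample $M$ independent entries of uniformly random old players and columns, and choose one with probability proportional to $Y^-$. Its player $p$ evaluates all columns. Try one cycle in which $J_1$ is her best column, $J_2$ is uniformly random, and $J_3$ is a uniformly random column owned by $p$.
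\item[(f)] Try $k$ independent exchanges in turn.
\end{enumerate}
In (c) and (e), nothing is done if all the weights are zero. We put $c=\theta/10$ after opening (f), and $c=10^{-4}$ after the others. In both cases $\eta=c/20$.

\subsection{One attempt}

With probability $1/2$ we make a \emph{short attempt}. Each old player in turn probes. If her saving is positive, she takes a random arc of value $\zeta$ in the block. We then apply Lemma~\ref{le:absorb} with the parameters $\gamma^{1/4}/12$ and $\sigma=2\zeta/K$. Otherwise we make the following long attempt. Either attempt fails if Lemma~\ref{le:absorb} is needed and its hypothesis does not hold.

\begin{center}
\fbox{\parbox{0.94\linewidth}{
\textbf{The long attempt}
\begin{enumerate}
\item Give each request a \emph{supply column}, chosen uniformly without replacement among the columns of its supplier. Mark these columns.
\item Run one of the openings (a)--(f), chosen uniformly.
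\item Run settling on the requests that have no pick, with initial loss $x$. An ordinary probe in a marked column is void. A probe that lowers the loss becomes the pick.
\item Serve the requests with ordinary picks by chains, as described below.
\item The supplier of a request with a rich pick has the surplus $x$ at the supply column. Cash these surpluses and those of Step 4, each at a uniformly random column that is neither marked nor ragged. Losses caused to the takers of Step 4 are debts.
\item Spread the vouchers, as described below.
\item In the order of their probes, rich picks and executed rich exchanges take random arcs of value $x$ and $\zeta$, respectively, in their blocks. All losses caused are debts.
\item If the targets are not yet met, apply Lemma~\ref{le:absorb} with the parameters $c/4$ and $\sigma=2G/M$, where $G$ is the sum of the vouchers.
\end{enumerate}}}
\end{center}

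\textbf{Chains} Consider a request of size $x$ with an ordinary pick in column $j$, owned by $q$. Choose and mark a uniformly random unmarked column $J$, and let $t$ be its owner. We form three two-player cuts with fraction $x$: the requesting player takes from $I_j$, player $q$ takes from $J$, and player $t$ takes from the supply column. All cuts of all chains lie in distinct columns. We apply Lemma~\ref{le:cuts} to all of them together, omitting those in which the taker values the column at zero.

A taker with entry $Y$ counts her arc $A$ at $x(1-Y^-)$ and has the debt $xY^-$. The owner loses $x-F$ instead of $x$, where $F=x-\rho(A)$. We record for her the debt $F^-$ and the surplus $F^+/2$.

If the pick has saving $z>0$, we raise the surplus of $q$ by $xz/4$. When $\rho(A)\le x/2$, the unused half of $F^+$ already covers this amount. Otherwise $q$ takes back from $A$ a $\frac12$-sliver of $\rho$-value $xz/4$. By~\eqref{eq:sliver} the requesting player loses at most a $z$-fraction of $A$. She keeps at least $(1-z)x(1+Y)=x$, and counts what she keeps at $x$. Every surplus in Steps 4 and 5 is at most $\gamma K$.

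\textbf{Spreading} Line up the vouchers along a segment of length $G$. Cut the segment into $k$ equal parts, and assign these to the old players by a uniformly random permutation. This splits the vouchers into $O(k)$ chunks. If a chunk of size $g$ on column $J$ goes to $t$ and $\mu_t(J)\ge1-\eta$, then $t$ takes from $J$ an $\eta$-sliver of value $(1-\eta)^2g$. We choose these slivers independently, with $\nu=\rho$, and later ones cover earlier ones. By~\eqref{eq:sliver}, the owner of $J$ loses at most the voucher. The \emph{bonus} of a player is the value of her slivers at the end of Step 6. It is at most $G/k$.

\begin{lemma}\label{le:ledger}
After Step 7, each player's counted value is at least her target plus her bonus minus her debts. An attempt asks $O(k+N+\log Q)$ queries in expectation and creates $O(k)$ cut points.
\end{lemma}

\begin{proof}
A request without a pick gives its player the debt $x$. A chain moves the amount $x$ from the supplier to the requesting player, up to the recorded debts and surpluses. A rich pick gives its player the value $x$ and leaves $x$ with the supplier. Trades change the counted values only by the recorded amounts. Cashing costs a player at most her surplus, and spreading costs her at most the vouchers she has received. This proves the first claim.

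An attempt makes $O(k)$ probes and evaluates $O(k)$ uniformly random columns. At most one player evaluates all columns. The columns used by trades, chains and cashing are distinct, and each is evaluated $O(1)$ times. Spreading makes $O(k)$ evaluations of columns that are not ragged. All of this costs $O(k+N')$ expected queries. Finally, $O(k)$ arcs and slivers are taken, and Lemmas~\ref{le:absorb} and~\ref{le:cuts} are each applied at most once.
\end{proof}

At most $25k/\kappa$ columns are ever marked. For large $K$, a probe in Step 3 is therefore void with probability at most $\kappa/2$. Moreover, at least half of the columns are always neither marked nor ragged.

\section{The success probability of an attempt}\label{sec:analysis}

In this section $o(\cdot)$ refers to $\gamma\to0$ with $K$ fixed. The constants in $\Omega(\cdot)$ may depend on $K$ but not on $\gamma$, and those in $O(1/K)$ are absolute. All estimates are uniform over the inputs. By Markov's inequality, a nonnegative quantity with expectation $o(a)$ is $o(a)$ outside an event of probability $o(1)$. We may discard finitely many such events whenever we claim a probability $\Omega(1)$.

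\subsection{Measuring disagreement}

Let $Y$ be the entry of a uniformly random old player for a uniformly random column. Define
\[
\epsilon=\E Y^-=\E Y^+,\qquad\tau=\inf\{u>0:\ M\,\E\min(Y^-,u)\le\theta u\}.
\]
The function $\E\min(Y^-,u)/u$ is continuous and nonincreasing. Hence, even if $\tau=0$,
\begin{equation}\label{eq:tau}
M\,\E\min(Y^-,\tau)=\theta\tau,\qquad M\Pr(Y^->\tau)\le\theta .
\end{equation}
Let $T$ be the sum of the levels of the menus of all requests. The protocol does not know $\epsilon$, $\tau$ or $T$.

Call a column \emph{$a$-liquid} if at most an $a$-fraction of the old players have an entry below $-a$ for it. We need three facts.
\begin{itemize}
\item[(L1)] The fraction of columns that are not $a$-liquid is at most $\epsilon/a^2$.
\item[(L2)] In each column, at most a $\theta$-fraction of the old players have $Y^->\tau$. So if $a\ge\max(\tau,\theta)$, every column is $a$-liquid.
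\item[(L3)] At most $\tau$ columns are not $0.01$-liquid.
\end{itemize}
The first follows from the definition of $\epsilon$, and the second from~\eqref{eq:tau}. The third follows from (L2) if $\tau\le0.01$. Otherwise each such column contributes at least $10^{-4}$ to $M\,\E\min(Y^-,\tau)=\theta\tau$.

\begin{lemma}\label{le:short}
If $\epsilon>\gamma^{1/4}$, the short attempt succeeds with probability at least $\gamma^{1/4}/12$.
\end{lemma}
\begin{proof}
Given a probe with saving $z>0$, the arc has expected $\rho$-value at most $\zeta(1-z/2)$. The expected loss from overlaps among the arcs is at most $k^2\zeta^2/M$. By~\eqref{eq:probe}, the total counted value therefore rises by at least $k\zeta(\epsilon/2-\zeta)\ge k\zeta\epsilon/3$ in expectation. It never rises by more than $k\zeta$. So with probability at least $\epsilon/6$, it rises by at least $k\zeta\epsilon/6=\sigma M\epsilon/12$.

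The counted value of an old player exceeds her target by at most $\zeta+\gamma K$, which is less than $\sigma$ times her target. Thus the hypothesis of Lemma~\ref{le:absorb} holds.
\end{proof}

From now on we assume that $\epsilon\le\gamma^{1/4}$. By (L1), only an $o(1)$ fraction of the columns is not $\eta$-liquid.

\subsection{The opening finds a gain}

In the next two lemmas, probabilities include the choice of the supply columns. A given column is a supply column with probability at most $3/K$, independently of the samples drawn in the opening.

\begin{lemma}\label{le:request}
If $T>0$, then one of the openings (b) and (c) produces, with probability $\Omega(1)$, picks with $\sum Z^+\ge100T$.
\end{lemma}

\begin{proof}
Put $b=100T$. Call a request \emph{light} if its menu never exceeds $b$, and \emph{heavy} otherwise.

Suppose that $\sum_{\rm light}\E Z_i^*\ge4b$, and consider opening (b). Given the probes of a request, the column of an ordinary probe is already marked with probability at most $3/K+300k/(\kappa M)\le1/2$. So the adopted probes of light requests have expected total at least half of $\sum_{\rm light}\E Z_i^*$. By Lemma~\ref{le:pz}, this total is at least $b$ with probability $\Omega(1)$.

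Suppose instead that $\sum_{\rm light}\E Z_i^*<4b$, and consider opening (c). Since $\E Z_i^*\ge\E Z_i^+\ge\E Z_i^-$, the light requests have $\sum Z_i^-\le8b$ with probability at least $1/2$. For a light request with level $m_i>0$, inequality~\eqref{eq:level} gives $\E Z_i^+\ge\E Z_i^-\ge m_i/2$. Then~\eqref{eq:star} gives $\E Z_i^*\ge800m_i$. So the light levels sum to less than $T/2$, and the heavy levels to more than $T/2$.

By~\eqref{eq:level} and Markov's inequality, the heavy requests have $\sum Z_i^-\ge T/4$ with probability at least $1-2\kappa$. Hence a heavy request is chosen with probability $\Omega(1)$. Its best probe has $Z>b$, and can be adopted with probability at least $1-3/K$.
\end{proof}

In the rest of this section we charge each rich arc in advance with a debt of $1/20$ of its value. This charge is justified at the end.

\begin{lemma}\label{le:old}
If $\tau>0$, then one of the openings (d), (e) and (f) produces, with probability $\Omega(1)$, vouchers of total $G_1=\Omega(\zeta\tau)$ and debts of total at most $(1-2c)G_1$. The vouchers on columns that are not $\eta$-liquid total $o(G_1)$.
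\end{lemma}

\begin{proof}
Call an old player \emph{unpopular} if $\Pr(Y(t,j)\ge-\theta/4)\le1/100$, where $t$ is a uniformly random old player and $j$ is a uniformly random column of hers. The other old players are \emph{popular}. Let $\beta$ be the fraction of unpopular players. Then $\beta\le5\epsilon/\theta=o(1)$. If $\tau\le\theta$, then $\beta=0$, because the columns of one unpopular player would contribute at least $K\tau/5$ to $M\,\E\min(Y^-,\tau)$.

Put $b=\min(\tau,\theta)$, and clip the entries to $\hat Y=\max(-3b,\min(Y,b))$. Write $\E'$ for expectation conditioned on the player and the owner of the column being popular. Let
\[
\Lambda=\E'|\hat Y|+\theta\beta .
\]
Let $\E_j$ denote the average over all columns. For each old player $p$ we define $e_p\ge0$ as follows.
\begin{itemize}
\item If $\tau>\theta$, let $e_p=\E_j(Y(p,j)-\theta)^+$.
\item If $\tau\le\theta$, call $p$ \emph{heavy} if some entry of hers exceeds $\tau$. Let $e_p=3\E_j\min(Y^-(p,j),\tau)$ for heavy $p$, and $e_p=0$ otherwise.
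\end{itemize}
Since $\E_jY(p,j)=0$, in both cases $\E_j\hat Y(p,j)\ge-e_p$. Let $e$ be the average of $e_p$, and $\epsilon'$ the average of $\E_jY^-(p,j)=\E_jY^+(p,j)$, over the popular players. From~\eqref{eq:tau} we get
\begin{equation}\label{eq:Lambda}
\begin{aligned}
&\text{if }\tau\le\theta:&&\Lambda\ge\theta\tau/M;\\
&\text{if }\tau>\theta:&&\epsilon'\le e+\Lambda\quad\text{and}\quad\theta\tau/M\le\epsilon\le\epsilon'+\beta\le e+2\Lambda/\theta .
\end{aligned}
\end{equation}

\emph{Case 1: $e\le\Lambda/130$.} We use opening (d). Consider one cycle, conditioned on the owners $q_1,q_2,q_3$ of $J_1,J_2,J_3$ being popular, and extend $\E'$ to this experiment. Let $H=\hat Y_1+\hat Y_2+\hat Y_3$. Let $a(p)$ be the mean clipped entry of $p$ over the columns of popular owners, and let $\bar a=\E'\hat Y$. Then $\E'H=3\bar a$, and
\[
\E'[H\mid q_3,J_1]-\E'[H\mid q_3]=\hat Y_1+a(q_1)-a(q_3)-\bar a .
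\]
We have $\E'|H|=2\E'H^+-3\bar a$ and $\E'|a|=\bar a+2\E'a^-$. Therefore
\begin{equation}\label{eq:cycle}
\E'|\hat Y|\le2\E'|H|+2\E'|a|+|\bar a|\le4\E'H^++9\E'a^- .
\end{equation}

Removing the columns of unpopular owners gives $(1-\beta)a(p)\ge-e_p-\theta\beta$. Hence $9\E'a^-\le10(e+\theta\beta)$. On the removed columns, at least $98\%$ of the entries of popular players are below $-\theta/4$, so their mean clipped entry is at most $-\theta/5$. Thus $(1-\beta)\bar a\ge\theta\beta/5-e$. As $\E'H^+\ge3\bar a$, it follows that $\theta\beta\le5e+\frac53\E'H^+$. Together with~\eqref{eq:cycle}, this yields
\[
\Lambda\le23\,\E'H^++65e,\qquad\text{and so}\quad\E'H^+\ge\Lambda/46 .
\]

Let $Y'_i$ be the entry for $J_i$ of the owner of the $i$th voucher column, and put
\[
U=\Bigl(H^+-\sum_i\bigl(0.001\,\hat Y_i^-+\hat Y_i^+(2\theta+Y_i'^-)\bigr)\Bigr)^+ .
\]
If $H>0$, then no entry was clipped from below. So~\eqref{eq:cash} shows that the score is at least $U$ whenever $U>0$.

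We claim that $\E'[\hat Y_i^+Y_i'^-]\le3\theta\Lambda$. If $\tau\le\theta$, then (L2) shows that $Y'^-_i$ has mean at most $2\theta$ for every fixed $J_i$, which suffices. If $\tau>\theta$, then unpopular owners of the voucher column contribute at most $\beta\Lambda\le\theta\Lambda$, and popular ones at most $\theta\epsilon'\le2\theta\Lambda$.

Given $q_{i-1}$ and $J_i$, the cycle is dropped with probability $O(1/K)$. Indeed, $J_{i-1}$ is uniform among $K$ columns, any given column is already marked with probability at most $9/K$, and a voucher column is ragged with probability at most $1/K$. Since $U\le\sum_i\hat Y_i^+$, we obtain
\[
\E'[U;\text{ not dropped}]\ge\Lambda/46-3\bigl(0.001+5\theta+O(1/K)\bigr)\Lambda\ge\Lambda/60 .
\]

Apply Lemma~\ref{le:pz} to the $k$ cycles. As the independent variables take $\sum_i\hat Y_i^+\le3b$ for cycles with popular owners, and $0$ for the others. Each has mean at most $3\Lambda$, and $k\Lambda=\Omega(\tau)$ by~\eqref{eq:Lambda}. With probability $\Omega(1)$ we get $G_1=\Omega(k\Lambda)=\Omega(\tau)$. The debts are at most $G_1/1.001\le(1-2c)G_1$.

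If $\tau\le\theta$, all columns are $\eta$-liquid by (L2). If $\tau>\theta$, the surpluses $g_i$ of all $k$ cycles have expected total $3k\E\hat Y^+\le6k\Lambda$, and they are independent of the voucher columns. So the vouchers on columns that are not $\eta$-liquid have expected total $o(k\Lambda)$.

\emph{Case 2: $e>\Lambda/130$ and $\tau\le\theta$.} We use opening (e). By~\eqref{eq:Lambda}, $M\,\E[\min(Y^-,\tau);\text{heavy}]\ge\theta\tau/390$. By~\eqref{eq:tau}, the negative parts of $M-1$ independent entries sum to at most $\tau$ with probability at least $1-2\theta$. So a heavy player $p$ is chosen with probability at least
\[
(1-2\theta)\,M\,\E\Bigl[\frac{Y^-}{Y^-+\tau};\text{ heavy}\Bigr]\ge(1-2\theta)\frac{\theta}{780}=\Omega(1).
\]

In this event $g_1\ge\tau$. By (L2) and~\eqref{eq:cash}, the first voucher is at least $(1-3\theta)\tau$ with probability at least $1-\theta$. By~\eqref{eq:tau}, both $\min(Y_2^-,\tau)$ and $\min(Y_3^-,\tau)$ have expectation at most $\theta\tau/K$. So, except with probability $O(1/K)$, we have $Y_2^-+Y_3^-\le\tau/4$ and the cycle is not dropped. Its score is then at least $\tau/2$. All columns are $\eta$-liquid by (L2).

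\emph{Case 3: $e>\Lambda/130$ and $\tau>\theta$.} We use opening (f). By~\eqref{eq:Lambda}, $e=\Omega(\epsilon)$ and $k\epsilon=\Omega(\tau)=\Omega(1)$. Call a probe \emph{good} if its player values the probed column at least at $1+\theta$. A probe of $p$ is good with probability $\E_j[1+Y;\,Y\ge\theta]\ge e_p$. The expected number of good probes in the $k$ exchanges is at most $2k\epsilon/\theta$.

Given a popular $p$ and her good probe, the exchange is executed with probability at least $1/100-O(1/K)\ge1/200$. Here we use that each earlier exchange uses a given column with probability at most $102/M$. By Lemma~\ref{le:pz}, with probability $\Omega(1)$ the number of executed exchanges is $\Omega(k\epsilon)$.

Each of them creates a voucher of size at least $(1-\theta/20)(1-\theta/4)\zeta$. Its debt is at most $\zeta/((1-\theta/20)(1+\theta))$. The ratio of the two is at least $1+\theta/2$, so the debts total at most $(1-2c)G_1$. Also $G_1=\Omega(\zeta k\epsilon)=\Omega(\zeta\tau)$. Finally, the voucher columns are independent of the probes. So the vouchers on columns that are not $\eta$-liquid have expected total $o(\zeta k\epsilon)$.
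\end{proof}

\subsection{The remaining steps}

Let $S$ be the total surplus cashed in Step 5. By construction, $S\ge\frac14\sum Z^+$, where the sum runs over all picks.

\begin{lemma}\label{le:place}
Given any outcome of Steps 1 and 2, the following holds with probability $\Omega(1)$. The debts of Steps 3--5, including the charges for rich picks, total at most $2T+\gamma K\tau+S/10$. The vouchers of Step 5 total at least $0.9(S-\gamma K\tau)$, and those on columns that are not $\eta$-liquid total $o(S)$.
\end{lemma}

\begin{proof}
With probability at least $1/2$, the losses after Step 3 total at most $2T$, by Lemma~\ref{le:settle}. They bound the debts of the requesting players, because $xY^-\le xz^-$ for an ordinary pick.

Consider the second and third takers in the chains. An old player is the second taker at most $K$ times, and her column $J$ is uniform up to a factor $2$. The supply columns are distinct, and the third taker is uniform up to a factor $2$. By~\eqref{eq:tau}, the sum of $\min(Y^-,\tau)$ over all these takers has expectation at most $4\theta\tau$. The expected number of them with $Y^->\tau$ is at most $4\theta$. So with probability at least $1-8\theta$, their debts total at most $\gamma K\tau$.

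With probability at least $1/20$, Lemma~\ref{le:cuts} gives $\sum F^-\le\sum F^+/100\le S/50$. The charges for rich picks are at most $S/20$. Cashing a surplus $g$ covers each point with probability at most $20g/\theta$, and a taker's arc is counted at no more than $\gamma K$. So the losses of the takers in Step 5 have expectation $o(S)$. These three amounts total at most $S/10$.

By (L3), at most $\gamma K\tau$ of the surplus lies in columns that are not $0.01$-liquid. Consider a surplus $g$ in any other column. The owner of its voucher column is uniform up to a factor $2$, so by~\eqref{eq:cash} the voucher falls short of $g$ by at most $0.04g$ in expectation. Markov's inequality gives the bound on the vouchers with probability at least $1/2$. The last claim follows from (L1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:round}]
By Lemmas~\ref{le:ledger} and~\ref{le:short}, it suffices to show that the long attempt succeeds with probability $\Omega(1)$ when $\epsilon\le\gamma^{1/4}$. Let $\Delta$ be the total debt, with rich arcs charged in advance. We first show that with probability $\Omega(1)$,
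\begin{equation}\label{eq:goal}
\Delta\le(1-c)G,
\end{equation}
and the vouchers on columns that are not $\eta$-liquid total $o(G)$. The required opening is chosen with probability $1/6$, and we assume the event of Lemma~\ref{le:place}. There are three cases.
\begin{itemize}
\item If $T=\tau=0$, use opening (a). Then $\Delta\le S/10$ and $G\ge0.9S$.
\item If $T>\gamma^{3/4}\tau$, use Lemma~\ref{le:request}. Then $S\ge25T$ and $\gamma K\tau=o(S)$. So $\Delta\le S/5$ and $G\ge0.8S$.
\item If $\tau>0$ and $T\le\gamma^{3/4}\tau$, use Lemma~\ref{le:old}. Then $2T+\gamma K\tau=o(G_1)$. So $\Delta\le(1-2c+o(1))G_1+S/10$ and $G\ge(1-o(1))G_1+0.9S$.
\end{itemize}
Each case gives both claims. If $G=0$, then~\eqref{eq:goal} shows that there are no debts and no rich arcs, so all targets are met. Assume that $G>0$.

\emph{Spreading.} Every voucher is at most $\eta^2$. Indeed, it is at most $\theta\le\eta^2$ when $c=10^{-4}$, and at most $\zeta$ after opening (f). The recipient of each chunk is uniform, so a chunk on an $\eta$-liquid column is used with probability at least $1-\eta$. Its sliver is worth at least $1-2\eta$ times the chunk. Later slivers cover each of its points with probability at most $\eta^2/\eta=\eta$. Thus the total bonus falls short of $G$ by at most $5\eta G$ in expectation. With probability at least $1/2$, the total bonus is at least $(1-10\eta)G=(1-c/2)G$.

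\emph{Rich arcs.} Let $W$ be their total value. We show that they cause a loss of at most $W/20$, as charged. Before Step 7, the total counted value in any column is at most $2$. A rich arc of value $y$ covers each point of its block with probability $y/100$. So with conditional probability at least $1/2$, the rich arcs destroy at most $4W/100$ of the value counted before Step 7.

To bound their mutual overlaps, imagine that each arc is chosen as soon as its probe is made, but is not inspected until Step 7. Let $W_i\le W$ be the value of the rich arcs adopted before the $i$th probe. Given the past, the arc of this probe covers any point with probability at most $\zeta/M$. So the loss it causes to earlier rich arcs, divided by $W_i$, has expectation at most $\zeta/M$; we read $0/0$ as $0$. A pick made in opening (c) has no earlier rich arc to damage. There are $O(k)$ probes, so these ratios have expected sum $o(1)$. Hence the mutual losses are at most $W/100$, except with probability $o(1)$.

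\emph{Absorbing.} With $\sigma=2G/M$, every bonus is at most $G/k$, which is at most $\sigma$ times the target of an old player. Normalize the value of the cake to $1$. Lemma~\ref{le:ledger} and~\eqref{eq:goal} give
\[
\sum_p\min(u_p-w_p,\sigma w_p)\ge\frac{(1-c/2)G-\Delta}{M}\ge\frac c4\,\sigma .
\]
There are at most $12k$ vouchers, so $\sigma\le24\eta^2/K\le c/400$. By Lemma~\ref{le:absorb}, Step 8 succeeds with probability at least $1/2$.

Finally, fix $\Gamma$ so large that all $o(\cdot)$ terms above are small enough. An attempt then succeeds with probability at least an absolute positive constant, and the expected number of attempts is $O(1)$.
\end{proof}

\section{The lower bound}\label{sec:lower}

As in the deterministic bound of Cseh and Fleiner~\cite{CF20}, the logarithmic term comes from players with the Lebesgue measure $\lambda$, who force a player with a small demand to accept a short piece.

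\begin{theorem}\label{th:lower}
Fix demands $d_1\le\dots\le d_n$ with sum $D$. Suppose that on every input, a randomized protocol asks at most $q$ queries in expectation and returns a proportional division with probability at least $2/3$. Then
\[
q\ge\frac{2n}3-1\qquad\text{and}\qquad q\ge\frac13\log_2\frac{D}{6d_1}.
\]
In particular, $q=\Omega(n+\log D)$ if $d_1=1$.
\end{theorem}

\begin{proof}
Normalize the value of the cake to $1$. Let $B=[y,y+\omega)$, where $y$ is uniform in $[0,1-\omega]$. For a fixed piece $X$, the probability that $X$ meets $B$ tends to $\lambda(X)$ as $\omega\to0$. By dominated convergence, we may also average this limit over the protocol's random choices.

For the first bound, start with the input in which every player has the measure $\lambda$. Choose a uniformly random player $p$, and replace her measure by the uniform distribution on $B$. The runs on the two inputs coincide unless the original run queries $p$, which has probability at most $q/n$. If they coincide, success requires the piece of $p$ to meet $B$. The expected length of that piece in the original run is $1/n$. Letting $\omega\to0$ gives $2/3\le(q+1)/n$.

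For the second bound, put $f=d_1/D$ and $\delta=f/2$. Give player $1$ the density $1-\delta$ and an additional mass $\delta$ spread uniformly on $B$. Everyone else has the measure $\lambda$. In a proportional division, the piece of player $1$ has length at most $f$, and therefore it must meet $B$.

Say that a query to player $1$ \emph{hits} if the evaluated or returned point lies in the closure of $B$. A fixed query hits only for values of $y$ in an interval of length at most $\delta/(1-\delta)+\omega\le f+\omega$. If it does not hit, there are only two possible answers, and they do not depend on $y$ or $\omega$. An eval query at $x$ returns $(1-\delta)x$ or $(1-\delta)x+\delta$. A cut query at $\alpha$ returns $\alpha/(1-\delta)$ or $(\alpha-\delta)/(1-\delta)$.

Fix the random choices of the protocol. Its runs with at most $3q$ queries and no hit lie in a binary tree that does not depend on $y$ or $\omega$. This tree has at most $2^{3q}$ query nodes and at most $2^{3q}$ outputs. As $\omega\to0$, each query node accounts for probability at most $f$ of a hit, and each output accounts for probability at most $f$ of success. By Markov's inequality, the protocol succeeds within $3q$ queries with probability at least $1/3$. Hence $1/3\le2^{3q}\cdot2f$.
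\end{proof}

The demands $(1,\dots,1,D-n+1)$ and Theorem~\ref{th:upper} now give our main result.

\begin{theorem}
For all $2\le n\le D$, the worst-case randomized query complexity of proportional cake cutting with $n$ players and total demand $D$ is $\Theta(n+\log D)$. For equal shares it is $\Theta(n)$.
\end{theorem}

\section{Irrational demands}\label{sec:irrat}

Theorem~\ref{th:upper} requires rational shares. Because it depends on $D$ only through an additive logarithm, rounding real shares is cheap.

\begin{corollary}
Let $w_1,\dots,w_n$ be positive real shares with sum $1$, and let $0<\varepsilon<1$. A division that gives each player $p$ at least the share $(1-\varepsilon)w_p$ can be found with $O(n+\log(1/\varepsilon))$ expected queries.
\end{corollary}

\begin{proof}
Put $D=\lceil n/\varepsilon\rceil$ and $d_p=\lceil(1-\varepsilon)w_pD\rceil$. These demands sum to at most $(1-\varepsilon)D+n\le D$. Add the difference to $d_1$ and apply Theorem~\ref{th:upper}.
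\end{proof}

We do not determine the randomized complexity of exact division with irrational shares.

\end{document}
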